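# On the characters of $p$-adic Banach representations and of the sheaf cohomology of period domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach a trace to every admissible locally analytic representation of a $p$-adic reductive group with regular infinitesimal character. We prove an analogue of Harish-Chandra's regularity theorem: if the representation is a subquotient of the locally analytic vectors of an admissible Banach representation with such an infinitesimal character, then the trace is a locally analytic function on the regular semisimple set. We compute this function for Orlik–Strauch representations and show that it is integral on hyperbolic elements for unitary Banach representations. As applications we obtain supersingular constituents for $\mathrm{GL}_2$ over fields of even degree and a fixed point formula for $p$-adic period domains.

## 1. Introduction

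Characters of infinite-dimensional representations go back to Harish-Chandra. For real reductive groups, and for smooth representations of $p$-adic ones, he showed that the trace of a test function is given by a function on the regular semisimple set [HC1, HC2]. The discrete series, which occur in the sheaf cohomology of complex period domains, are singled out by their characters on elliptic elements.

The sheaf cohomology of $p$-adic period domains leads instead to locally analytic representations. Orlik [Or] described them for Drinfeld's half space. Spenke [Sp] treated period domains in complete flag varieties, under a density assumption. For these representations, and for the Banach representations of the $p$-adic Langlands program, a general character theory has been missing. There is no Haar measure on locally analytic functions, and distributions do not in general act by nuclear operators. Diepholz [Di] proposed a definition on compact subgroups of a maximal split torus. He recovered the smooth characters there and computed the principal series of $\mathrm{SL}_2(\mathbb Q_p)$ and of Iwahori subgroups, but left existence in general open.

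In this paper we construct characters on the whole regular semisimple set $G_{\rm rs}$ of a connected reductive group $G$ over $\mathbb Q_p$. Fix a regular character $\lambda$ of the centre $Z$ of the enveloping algebra. A representation is *of type $\lambda$* if a power of $\ker\lambda$ kills its dual. Our *test functions* are the compactly supported locally analytic $\lambda$-eigenfunctions which are invariant under conjugation by an open subgroup. For every admissible locally analytic $V$ of type $\lambda$ we define an invariant linear form $\operatorname{tr}(\,\cdot\mid V)$ on them, additive in $V$. It computes Lefschetz numbers of Hecke operators (cf. Lemma 3.4). Our main result is the following.

**Theorem 1.1** (Theorem 3.6). *Let $\Pi$ be an admissible Banach representation of $G$ such that $\Pi^{\rm la}$ is killed by an ideal of finite codimension in $Z$. Let $V$ be a subquotient of $\Pi^{\rm la}$ of type $\lambda$. There is a unique invariant locally analytic eigenfunction $\Theta_V$ on $G_{\rm rs}$, with eigencharacter dual to $\lambda$, such that*
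$$\operatorname{tr}(f\mid V)=\int_G\langle f,\Theta_V\rangle(g)\,dg$$
*for all test functions $f$ supported in $G_{\rm rs}$.*

Here $\langle f,\Theta_V\rangle$ is the locally constant part of the product of $f\Theta_V$ with the Weyl discriminant (cf. subsection 2.2). There is no restriction on $p$, and restriction of scalars covers all $p$-adic fields. The theorem applies to many Hecke eigenspaces in completed cohomology, cf. [DPS1]. It fails for general admissible $V$ (cf. Remark 3.7).

We outline the proof. At each radius, the dual of $V$ has a finite projective resolution over the central reduction of a completed enveloping algebra. Test functions are traces on that algebra, so we can form a Hattori–Stallings trace [St]. For a Banach representation we show that analyticity transversal to a maximal torus forces extra analyticity along the torus. The trace is then both analytic and periodic along the torus, hence constant. This makes it independent of the radius.

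Three ingredients have earlier sources. Twisted traces on enveloping algebras and their relation to Verma characters are studied in [ES]. The comparison of graded modules at large radii, and the use of symbols of central elements, come from work on dimension bounds [AW, DPS2, So]. Traces of compact Hecke operators are used as in [Ur].

The character can be computed for the representations $\mathcal F^G_P(N,\pi)$ of Orlik and Strauch.

**Theorem 1.2** (Theorem 3.9). *If $Z$ acts on $N$ through $\lambda$, then the character of $\mathcal F^G_P(N,\pi)$ is*
$$\Theta(g)=\sum_{x\in (G/P)^g}\frac{\theta_\pi(g_x)\,\operatorname{ch}N(g_x^{-1})}{|\det(1-\operatorname{Ad}g_x^{-1}\mid\mathfrak g/\mathfrak p)|},\qquad g_x=x^{-1}gx,$$
*where $\theta_\pi$ is Harish-Chandra's character of $\pi$.*

For $P=G$ this recovers the characters of smooth and of algebraic representations. For unitary representations there is a constraint, whose main consequence can be stated without characters.

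**Theorem 1.3** (Theorem 3.10, Corollary 3.11). *Let $\Pi$ be admissible and unitary with regular infinitesimal character.*

*i) The character of $\Pi^{\rm la}$ takes integral values on hyperbolic elements.*

*ii) Let $G=\mathrm{GL}_n(E)$ with $[E:\mathbb Q_p]$ even. Suppose that $\Pi^{\rm la}$ has a subquotient $\operatorname{Ind}_B^G\chi$ with $\chi$ generic and not linked to a unitary character. Then $\Pi^{\rm la}$ has infinite length or a constituent which is not an Orlik–Strauch representation. For $n=2$ and $p>2$ the latter holds.*

The last sentence uses Ding's finite length theorem [Din]. Over $\mathbb Q_p$, in contrast, a generic trianguline Galois representation gives an extension of two non-unitary principal series of $\mathrm{GL}_2(\mathbb Q_p)$ [LXZ].

Finally, let $C_\bullet$ be Spenke's complex for a line bundle $\mathcal E$ on the flag variety $\mathscr F$.

**Theorem 1.4** (Theorem 3.13). *For $g\in G_{\rm rs}$ one has*
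$$\sum_i(-1)^i\,\Theta_{H_i(C_\bullet)}(g^{-1})=\sum_{x\in\mathscr F^g}m(g,x)\,\frac{\operatorname{tr}(g\mid\mathcal E_x)}{\det(1-g\mid T_x^*\mathscr F)}$$
*with explicit rational numbers $m(g,x)$, equal to $1$ for $x$ in the period domain $\mathscr F^{\rm wa}$. If $g$ is elliptic, all fixed points lie in $\mathscr F^{\rm wa}$.*

This statement about $C_\bullet$ is unconditional. The identification $H_i(C_\bullet)=H^i(\mathscr F^{\rm wa},\mathcal E)'$ depends on [Sp, Assumption 3.16]. For Drinfeld's half space no assumption is needed (cf. Example 3.14).

We do not treat singular infinitesimal characters, nor the behaviour of $\Theta_V$ near singular elements. Unlike in the smooth theory, characters of irreducible representations can be linearly dependent (cf. Remark 3.12).

Section 2 collects what we need on distribution algebras, eigenfunctions and the functor $\mathcal F^G_P$. Section 3 defines the trace and proves the four theorems in turn.

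### 1.1. Notations

The coefficient field $L$ is finite over $\mathbb Q_p$, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $k$. We normalize $|p|=p^{-1}$ and put $\omega=p^{-1/(p-1)}$. All constructions commute with finite extensions of $L$, and we enlarge $L$ when convenient. In particular $\omega\in|L|$, and $L$ splits all maximal tori.

Tori and parabolic subgroups of $G$ are defined over $\mathbb Q_p$, and Gothic letters denote Lie algebras. We write $U=U(\mathfrak g_L)$. Its centre $Z$ is central in the distribution algebra $D(G)$. *Regular* means that the Harish-Chandra parameter of $\lambda$ has trivial stabilizer in the absolute Weyl group $W$. For a $Z$-algebra $R$ we put $R_\lambda=R/(\ker\lambda)R$.

For an admissible locally analytic $V$, the dual $M=V'$ with the contragredient action is a coadmissible $D(G)$-module [ST2]. Subrepresentations are closed, induction is unnormalized, and the Haar measure of $G$ takes rational values.

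## 2. Preliminaries

### 2.1. Distribution algebras

A lattice $\Lambda\subset\mathfrak g$ is *small* if $[\Lambda,\Lambda]\subset p^2\Lambda$ and $\exp$ identifies $\Lambda$ with a uniform open subgroup $H$ of $G$. Every lattice becomes small after multiplication by a power of $p$. Choose a basis $x_i$ of $\Lambda$ and put $b_i=\exp(x_i)-1$.

For $q\in p^{\mathbb Q}$ with $\omega\le q<1$, let $D_q(H)$ be the completion of $D(H)$ for the norm $\|\sum c_\alpha b^\alpha\|=\sup|c_\alpha|q^{|\alpha|}$. By [ST2, §§3–4] it is noetherian and flat over $D(H)$. Its graded ring is the polynomial ring over $\operatorname{gr}L$ in the symbols $X_i$ of the $b_i$.

Put $q_n=\omega^{1/p^{n-1}}$. The series $x_i=\log(1+b_i)$ behaves as follows.

- For $q=q_n$, the terms of exponent $p^{n-1}$ and $p^n$ dominate. Both have norm $p^{n-1}\omega$.
- For $q_n<q<q_{n+1}$, the term $\pm b_i^{p^n}/p^n$ dominates, and its norm exceeds $p^{n-1}\omega$.

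A *level* is a subgroup $K=\exp(p\Lambda)$ with $\Lambda$ small. Let $A(K)$ be the completion of $U$ for the norm $\|\sum c_\alpha x^\alpha\|=\sup|c_\alpha|\omega^{|\alpha|}$. An inclusion of levels $K'\subset K$ gives a continuous map $A(K')\to A(K)$. When $\Lambda$ is fixed we write $K_n=\exp(p^n\Lambda)$. The next lemma is standard, cf. [AW, §10].

**Lemma 2.1.** *For $n\geq1$, the algebra $A(K_n)$ is the closure of $U$ in $D_{q_n}(H)$. It contains $D(K_n)$, and*
$$D_{q_n}(H)=A(K_n)\otimes_{D(K_n)}D(H).$$
*For every level $K$, the algebra $A(K)$ is noetherian and flat over $D(K)$ and over $U$. For coadmissible $M$, the module $M_K:=A(K)\otimes_{D(K)}M$ is finitely generated.*

*Proof.* The symbol of $p^nx_i$ is, up to sign, a monic polynomial of degree $p^n$ in $X_i$. So the monomials $x^\alpha$ are orthogonal, and $D_{q_n}(H)$ is free over the closure of $U$ on the $b^\alpha$ with all $\alpha_i<p^n$. These span the same space as a set of representatives for $H/K_n$. Since $\|p^nx_i\|=\omega^p<\omega$, the exponential series shows that the closure contains $K_n$, hence $D(K_n)$. This proves the first assertions.

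As a direct summand of $D_{q_n}(H)$, the algebra $A(K_n)$ is flat over $D(K_n)$. Finite generation of $M_{K_n}=D_{q_n}(H)\otimes_{D(H)}M$ follows as well. Finally, $A(K)$ arises from the $p$-adic completion of the noetherian enveloping algebra of an $\mathcal O$-Lie lattice by inverting $p$. Hence it is noetherian and flat over $U$. ∎

**Lemma 2.2.** *Every finitely generated module $N$ over $A=A(K)_\lambda$ has a finite resolution by finitely generated projective modules. The same holds over $U_\lambda$.*

*Proof.* Regular central reductions of enveloping algebras have finite global dimension [HS]. Applied to $\mathfrak g\times\mathfrak g$, this gives a finite resolution of $U_\lambda$ by finitely generated projective bimodules. By flat base change to $A\widehat\otimes A^{\rm op}$, we get a finite resolution of $A$ by direct summands of finite sums of copies of $A\widehat\otimes_L A$.

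Banach spaces over $L$ have orthonormal bases up to equivalence. So all terms, and $A$ itself, are projective right Banach $A$-modules, and the resolution splits as a complex of such modules. Applying $\widehat\otimes_AN$ gives a finite resolution of $N$ by projective Banach modules. By Schanuel's lemma, a high syzygy in a resolution of $N$ by finitely generated free modules is a projective Banach module. Being finitely generated, it is projective in the usual sense. ∎

**Lemma 2.3.** *Let $K,K'$ be compact open subgroups and $S=K'SK$ a compact set. Then $\sum_{g\in S/K}g\otimes g^{-1}\in D(G)\otimes_{D(K)}D(G)$ commutes with $D(K')$.*

*Proof.* The sum commutes with $K'$, which permutes $S/K$. Each term commutes with $D(K'')$ for $K''=K'\cap\bigcap_{g\in S}gKg^{-1}$. These two sets generate $D(K')$. ∎

### 2.2. Invariant eigenfunctions

Let $T$ be a maximal torus and $\mathfrak t^\perp=[\mathfrak t,\mathfrak g]$. Let $\mathfrak b=\mathfrak t_L\oplus\mathfrak n$ be a Borel subalgebra of $\mathfrak g_L$, with opposite nilradical $\mathfrak n^-$. Put
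$$\mathsf d_{\mathfrak b}(t)=\prod_{\alpha>0}(1-\alpha(t)^{-1}).$$
Let $\Xi$ be the set of the $|W|$ weights $\nu$ such that $Z$ acts through $\lambda$ on the Verma module $\operatorname{Ver}(\nu)=U\otimes_{U(\mathfrak b)}\nu$. A function $c$ on an open subset of $T$ has *weight* $\nu$ if, for each $t$, one has $c(t\exp x)=c(t)e^{\nu(x)}$ for $x$ near $0$.

A locally analytic function on an open subset of $G$ is *locally invariant* if the vector fields of the conjugation action kill it. It is a *$\lambda$-function* if moreover $\ker\lambda$ kills it. We call $\Theta$ a *$\lambda^\vee$-function* if $g\mapsto\Theta(g^{-1})$ is a $\lambda$-function.

Harish-Chandra's formula for the radial part of $Z$ [HC1] is an identity of algebraic differential operators. It says that locally invariant functions $f,\Theta$ on an open subset of $G_{\rm rs}$ are a $\lambda$- and a $\lambda^\vee$-function if and only if, on each $T$,
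$$\mathsf d_{\mathfrak b}(t)f(t)=\sum_{\nu\in\Xi}f_\nu(t),\qquad \mathsf d_{\mathfrak b}(t^{-1})\Theta(t)=\sum_{\nu\in\Xi}c_\nu(t),\tag{2.1}$$
with $f_\nu$ of weight $\nu$ and $c_\nu$ of weight $-\nu$. We put
$$\langle f,\Theta\rangle(t)=\sum_{\nu\in\Xi}f_\nu(t)c_\nu(t).$$
This is the weight zero part of $\det(1-\operatorname{Ad}t\mid\mathfrak g/\mathfrak t)f(t)\Theta(t)$, so it does not depend on $\mathfrak b$.

Near a regular $t\in T$, the map $(y,s)\mapsto\exp(y)s\exp(-y)$ on $\mathfrak t^\perp\times T$ is a chart. So locally invariant germs at $t$ are the same as germs on $T$. It follows that $\langle f,\Theta\rangle$ is locally constant. It also follows that the pairing is perfect on the $|W|$-dimensional spaces of germs.

**Lemma 2.4.** *Let $t\in T\cap G_{\rm rs}$. Let $\Lambda=(\Lambda\cap\mathfrak t)\oplus(\Lambda\cap\mathfrak t^\perp)$ be small, and put $T_n=\exp(p^n\Lambda\cap\mathfrak t)$. For large $m$ the following hold.*

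*i) The set $\mathcal U$ of $K_m$-conjugates of $tT_m$ is compact open in $G_{\rm rs}$. It carries $K_m$-invariant $\lambda$-functions which form a basis of the germs at each point.*

*ii) For $n\gg0$ and all $s\in tT_m$, each element of $sK_n$ is $K_m$-conjugate to an element of $sT_n$.*

*Proof.* Part i) follows from the chart above. For ii), consider $(y,x)\mapsto\log(s^{-1}\exp(y)s\exp(x)\exp(-y))$. This map is analytic near $0$, uniformly in $s$, with linear part $(\operatorname{Ad}s^{-1}-1)y+x$. By the inverse function theorem, for $n\gg0$ it maps $(\operatorname{Ad}s^{-1}-1)^{-1}(p^n\Lambda\cap\mathfrak t^\perp)\times(p^n\Lambda\cap\mathfrak t)$ onto $p^n\Lambda$. ∎

A *test function* is a compactly supported $\lambda$-function $f$ on $G$. A level $K$ is *adapted* to $f$ if $f$ is invariant under $K$-conjugation and each form $\delta\mapsto f(g\delta)$ on $D(K)$ extends continuously to $A(K)$. By compactness and Taylor expansion, all sufficiently small levels are adapted.

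For adapted $K$, the support of $f$ is bi-$K$-invariant, and $f$ is a linear form on $D(G)\otimes_{D(K)}A(K)_\lambda$. By density of Dirac distributions it satisfies
$$f(r\delta)=f(\delta r)\qquad(r\in D(K)).\tag{2.2}$$

### 2.3. The functor $\mathcal F^G_P$

Let $P$ be a parabolic subgroup and $\pi$ a smooth representation of finite length of its Levi quotient. Let $N$ be a finitely generated $U$-module with a compatible action of $P$. We require that $N$ be a union of finite-dimensional locally analytic $P$-representations, and that the two actions of $\mathfrak p$ agree.

Let $M(N,\pi)$ be the quotient of $D(G)\otimes_{D(P)}(N\otimes\pi')$ by the relations $\delta x\otimes n\otimes\xi=\delta\otimes xn\otimes\xi$ for $x\in\mathfrak g$. It is right exact in $N$. Each $N$ is the cokernel of a map between modules $U\otimes_{U(\mathfrak p)}N^0$ with $N^0$ finite-dimensional. For such a module we get $D(G)\otimes_{D(P)}(N^0\otimes\pi')$.

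Since $\pi$ is strongly admissible [ST1], $M(N,\pi)$ is finitely presented over $D(K)$, hence coadmissible. We call its dual $\mathcal F^G_P(N,\pi)$ an *Orlik–Strauch representation*. This extends the definition of [OS], cf. [AS].

For $x\in G/P$ let $P_x,N_x,\pi_x$ be the conjugated data. Let $M_x$ be the $D(K)$-submodule generated by $N_x\otimes\pi_x'$. Then $M(N,\pi)=\bigoplus_{x\in K\backslash G/P}M_x$.

**Lemma 2.5.** *For all sufficiently small $K$ and all $x$, one has*
$$A(K)\otimes_{D(K)}M_x=A(K)\otimes_UN_x\otimes(\pi_x^{K\cap P_x})'.$$

*Proof.* By right exactness we may take $N=U\otimes_{U(\mathfrak p)}N^0$. As $G/P$ is compact, for small $K$ every $K\cap P_x$ acts on $N^0_x$ through the exponential series. We drop $x$ from the notation.

Let $h=\exp y\in K\cap P$. In $A(K)\otimes_{D(K\cap P)}(N^0\otimes\pi')$, the element $h(1\otimes n\otimes\xi)$ equals $1\otimes hn\otimes h\xi$. By the exponential series it also equals $1\otimes hn\otimes\xi$. So $\pi'$ may be replaced by its coinvariants $(\pi^{K\cap P})'$, and the right side surjects onto the left.

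Conversely, the natural map from $N^0\otimes\pi'$ to the right side is continuous and $K\cap P$-equivariant. Hence it is $D(K\cap P)$-linear, and it gives the inverse. ∎

Suppose that $Z$ acts on $N$ through $\lambda$. Let $t\in P\cap G_{\rm rs}$. Its torus $T$ lies in $P$, and we choose $\mathfrak t_L\subset\mathfrak b\subset\mathfrak p_L$. By highest weight theory, $[N]=\sum m_\chi[\operatorname{Ver}(\chi)]$ in the Grothendieck group of $U_\lambda$-modules with compatible $T$-action. Here $\chi$ runs over finitely many locally analytic characters of $T$. We put
$$\operatorname{ch}N(t)=\sum m_\chi\,\chi(t)/\mathsf d_{\mathfrak b}(t).$$
Lemma 3.8 will show that this does not depend on $\mathfrak b$.

## 3. Character computations

### 3.1. Setup

Let $V$ be admissible, and suppose first that $\ker\lambda$ kills $M=V'$. Let $f$ be a test function and $K$ an adapted level. Write $R=D(K)_\lambda$ and $A=A(K)_\lambda$.

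Choose a resolution $F\to M$ by free $D(G)_\lambda$-modules. They are free over $R$, so $F_K=A\otimes_RF$ is a free resolution of $M_K$. By Lemma 2.2 there is also a finite resolution $Q\to M_K$ by finitely generated projective modules. Let $\alpha:F_K\to Q$ and $\beta:Q\to F_K$ be homotopy equivalences over $M_K$. In each degree $i$ we write
$$\beta(v)=\sum_j\mu_j(v)m_j,\qquad \mu_j\in\operatorname{Hom}_A(Q_i,A),\quad m_j\in F_i .$$

A graded map of $F_K$ has *finite rank* if its total image is finitely generated. The finite rank maps $F_{K,i}\to F_{K,i'}$ form the space $\operatorname{Hom}_R(F_i,A)\otimes_RF_{i'}$. For $i=i'$ we put
$$\tau_f(\ell\otimes m)=\sum_{g\in G/K}f\big(g\,\ell(g^{-1}m)\big).\tag{3.1}$$
The sum is finite, and it is balanced over $R$ by Lemma 2.3 and (2.2). For a map $\varepsilon$ of degree $0$ and finite rank, let $\tau_f(\varepsilon)=\sum_i(-1)^i\tau_f(\varepsilon_i)$.

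**Definition 3.1.** We put $\operatorname{tr}(f\mid V)=\operatorname{vol}(K)\,\tau_f(\varepsilon)$. Here $\varepsilon$ is any finite rank chain endomorphism of $F_K$ homotopic to the identity, for instance $\beta\alpha$.

**Proposition 3.2.** *This number is independent of $\varepsilon$, $F$ and $K$. It is linear in $f$, invariant under conjugation of $f$ by $G$, and additive in $V$.*

*Proof.* By (3.1), we have $\tau_f(\phi s)=\tau_f(s\phi)$ degree by degree, whenever $s$ has finite rank and $\phi$ is $D(G)$-linear. So $\tau_f$ kills $\partial s+s\partial$. Two choices $\varepsilon,\varepsilon'$ are both homotopic to $\varepsilon\varepsilon'$ through finite rank homotopies. This gives independence of $\varepsilon$. The same identity, applied to homotopy equivalences between two resolutions, gives independence of $F$.

Let $K'\subset K$ be a smaller level. For a $D(K')$-linear map $\phi$ from $F$ to a $D(K)$-module, put $\phi^\natural(m)=\sum_{h\in K/K'}h\phi(h^{-1}m)$. This is $D(K)$-linear by Lemma 2.3. We obtain an operation from endomorphisms of $F_{K'}$ to endomorphisms of $F_K$. It commutes with $\partial$, sends $1$ to $(K:K')$, and sends $\ell\otimes m$ to $\ell^\natural\otimes m$. By (3.1) it preserves $\tau_f$. If $\varepsilon'$ is a choice for $K'$, then $\varepsilon'^\natural/(K:K')$ is one for $K$. This gives independence of $K$, and linearity and invariance follow.

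For a short exact sequence, take a horseshoe resolution $F=F'\oplus F''$. Write choices for its two ends as $\varepsilon'=1-[\partial,s']$ and $\varepsilon''=1-[\partial,s'']$. Then $1-[\partial,s'\oplus s'']$ is triangular with diagonal $\varepsilon',\varepsilon''$. Its square has finite rank. Since $\tau_f$ only sees the diagonal blocks, additivity follows. ∎

For general $V$ of type $\lambda$, we sum over the graded pieces of a finite filtration whose duals are killed by $\ker\lambda$. By Schreier refinement this is well defined and additive. We say that $V$ *has the character* $\Theta_V$ if $\Theta_V$ is a $\lambda^\vee$-function on $G_{\rm rs}$ with
$$\operatorname{tr}(f\mid V)=\int_G\langle f,\Theta_V\rangle\,dg\tag{3.2}$$
for all test functions supported in $G_{\rm rs}$. Since the pairing is perfect, $\Theta_V$ is unique. Hence it is invariant and additive, and its existence can be checked locally.

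For the next two lemmas, $\ker\lambda$ again kills $M$. Let $S=\operatorname{supp}f$, and let $A^*$ be the linear dual of $A$. By (2.2), $\delta\mapsto f(\delta\,\cdot\,)$ is a map of $R$-bimodules $D(S)_\lambda\to A^*$. Consider the $R$-linear map
$$c:M\to D(S)_\lambda\otimes_RM,\qquad m\mapsto\sum_{g\in S/K}g\otimes g^{-1}m.$$
As $D(S)_\lambda$ and $A$ are flat over $R$, it induces a morphism $M_K\to A^*\otimes^{\mathbb L}_AM_K$ in the derived category of $A$. Represent this morphism by a chain map $Q\to A^*\otimes_AQ$. Its *trace* is the alternating sum of the diagonal entries, evaluated at $1\in A$.

**Lemma 3.3.** *This trace is $\operatorname{tr}(f\mid V)/\operatorname{vol}(K)$. If the $R$-module $M$ is a finite direct sum, only the diagonal blocks of $c$ contribute.*

*Proof.* Lift $c$ to $F$ by the same formula and compose with $\alpha$ and $\beta$. The trace in degree $i$ is then $\sum_{j,g}f(g\,\mu_j\alpha(g^{-1}m_j))=\tau_f((\beta\alpha)_i)$. For the last assertion choose $Q$ as a direct sum. ∎

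Now let $S=KtK$. Let $\mathcal D$ be a Banach $A$-module with a compact operator $t$ such that $h\circ t=t\circ(t^{-1}ht)$ for $h\in K\cap tKt^{-1}$. Then $D(S)$ acts on $\mathcal D$ by compact operators. The function $f(g)=\operatorname{tr}(g\mid\mathcal D)$ on $S$, extended by zero, is a test function to which $K$ is adapted. The formula
$$(\mathsf h\phi)(m)=\sum_{g\in S/K}g\,\phi(g^{-1}m)$$
defines a Hecke operator on $\operatorname{Hom}_R(F,\mathcal D)$, hence on $\operatorname{Ext}_R^*(M,\mathcal D)$. A subscript $a$ will denote its generalized eigenspace for $a\in\overline L$.

**Lemma 3.4.** *One has*
$$\operatorname{tr}(f\mid V)=\operatorname{vol}(K)\sum_{a\ne0}a\sum_i(-1)^i\dim\operatorname{Ext}^i_R(M,\mathcal D)_a.$$

*Proof.* The operator $\beta^*\mathsf h\alpha^*$ on the Banach complex $\operatorname{Hom}_A(Q,\mathcal D)$ is compact. In degree $i$ it factors through a finite power of $\mathcal D$ indexed by the $j$. Reversing the two factors shows that its trace is $\sum_{j,g}f(g\,\mu_j\alpha(g^{-1}m_j))$.

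By [Se], the trace of a compact operator is the sum of its eigenvalues. For $a\neq0$, the generalized eigenspaces form a finite-dimensional direct summand of the complex. Taking Euler characteristics gives the result. ∎

If $\mathcal D$ is an algebraic representation, then $\operatorname{Ext}^0_R(M,\mathcal D)=\operatorname{Hom}_K(\mathcal D',V)$. So the trace computes Lefschetz numbers on derived locally algebraic vectors.

### 3.2. Analyticity along a torus

In this subsection and the next, $\Pi$ and $V$ are as in Theorem 1.1.

**Proposition 3.5.** *For every maximal torus $T$ there are a small lattice $\Lambda=(\Lambda\cap\mathfrak t)\oplus(\Lambda\cap\mathfrak t^\perp)$ and a basis $x_1,\dots,x_r$ of $\Lambda\cap\mathfrak t$ with the following property. For $n\gg0$ and $u=\exp(p^{n-1}x_i)$, the operator $u-1$ has spectral radius $<\omega$ on $M_{K_n}$.*

*Proof.* Since $M\mapsto M_{K_n}$ is exact, we may take $V=\Pi^{\rm la}$.

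*The lattice.* Let $J\subset U$ be the annihilator of $M$. The ideal $\operatorname{gr}J\subset S(\mathfrak g_L)$ contains a power of every homogeneous invariant of positive degree. By Chevalley's theorem, its image in $S(\mathfrak g_L)/(\mathfrak t^\perp)=S(\mathfrak t_L)$ has finite codimension.

Choose a basis $x_1,\dots,x_r$ of $\mathfrak t$ and a basis of $\mathfrak t^\perp$. For some $e$ there are $z_1,\dots,z_r\in J$ of degree $e$ whose leading forms are congruent to $x_i^e$ modulo $\mathfrak t^\perp$. Divide the basis of $\mathfrak t^\perp$ by a large power of $p$. In the new basis,
$$z_i=x_i^e+(\text{monomials of degree $e$ with coefficients in }\varpi\mathcal O)+(\text{lower terms}).\tag{3.3}$$
This shape is preserved if we multiply the whole basis by a power of $p$ and rescale $z_i$. So we may assume that the basis spans a small lattice $\Lambda$. Let $H=\exp\Lambda$.

*The graded module.* Let $M^\circ\subset\Pi'$ be a finitely generated $\mathcal O[[H]]$-submodule spanning $\Pi'$. By [ST2, Theorem 7.1],
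$$M_q:=D_q(H)\otimes_{D(H)}M=D_q(H)\otimes_{\mathcal O[[H]]}M^\circ .$$
Filter $\overline M=M^\circ/\varpi M^\circ$ by the powers of the maximal ideal $\mathfrak m$ of $k[[H]]$. We claim that for all $q$ close to $1$ and a suitable quotient norm,
$$\operatorname{gr}M_q\cong\operatorname{gr}L\otimes_k\operatorname{gr}\overline M\tag{3.4}$$
as modules over the polynomial ring in the $X_i$.

Choose an exact sequence $\overline B_2\to\overline B_1\to\overline B_0\to\overline M\to0$ with finitely generated filtered-free $\overline B_j$, which stays exact after applying $\operatorname{gr}$. As $M^\circ$ is torsion free, it lifts to an exact sequence $B_2\to B_1\to B_0\to M^\circ\to0$ with free $B_j$. In $D_q(H)\otimes B_j$, give a basis vector of filtration degree $l$ the norm $q^l$.

Suppose that $a\in\mathcal O[[H]]$ reduces into $\mathfrak m^l$ and that $|\varpi|<q^l$. Then $\|a\|\le q^l$, and the class of $a$ in that degree is the class of its reduction in $\mathfrak m^l/\mathfrak m^{l+1}$. Only finitely many matrix entries occur. So for $q$ close to $1$ we have $\operatorname{gr}(D_q(H)\otimes B_\bullet)=\operatorname{gr}L\otimes\operatorname{gr}\overline B_\bullet$. This complex is exact in the middle, and the norms are discretely valued. Hence the last map is strict, which gives (3.4).

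*Conclusion.* Take $q_l<q<q_{l+1}$ with $l$ large. All basis vectors of $\Lambda$ then have the same large norm in $D_q(H)$. By (3.3), the symbol of $z_i$ is a unit times $X_i^{ep^l}$. As $z_i$ kills $M_q$, the variable $X_i$ is nilpotent on $\operatorname{gr}M_q$.

By (3.4), $X_i$ is nilpotent on $\operatorname{gr}\overline M$, and therefore on $\operatorname{gr}M_{q_n}$ for all $n\gg0$. So $b_i$ has spectral radius $q'<q_n$ on $M_{q_n}=M_{K_n}$. The spectral radius of $u-1=(1+b_i)^{p^{n-1}}-1$ is thus at most
$$\max_{j\ge1}\Big|\binom{p^{n-1}}{j}\Big|\,q'^{\,j}<\max_{j\ge1}\Big|\binom{p^{n-1}}{j}\Big|\,q_n^{\,j}=\omega .\qquad∎$$

### 3.3. Regularity

**Theorem 3.6.** *Let $\Pi$ be an admissible Banach representation such that $\Pi^{\rm la}$ is killed by an ideal of finite codimension in $Z$. Every subquotient $V$ of $\Pi^{\rm la}$ of type $\lambda$ has a character.*

*Proof.* By additivity we may assume that $\ker\lambda$ kills $M$. Let $t\in T\cap G_{\rm rs}$. Take $\Lambda$ from Proposition 3.5, and $m,\mathcal U$ from Lemma 2.4. Let $\varphi$ be one of the basis functions on $\mathcal U$, extended by zero. For large $n$ and $g\in\mathcal U$ put
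$$a_n(g)=\operatorname{tr}(\varphi\,1_{gK_n}\mid V)/\operatorname{vol}(K_n).$$
This function is invariant under $K_m$-conjugation. It suffices to show that it is independent of $n\gg0$. Indeed, its limit $a_\varphi$ is then locally constant, and $\operatorname{tr}(\psi\varphi\mid V)=\int\psi\,a_\varphi\,dg$ for all locally constant $\psi$. The conditions $\langle\varphi,\Theta_V\rangle=a_\varphi$, for all basis functions $\varphi$, define $\Theta_V$ on $\mathcal U$.

*Claim. For $n\gg0$ and all $s\in tT_m$, the function $a_n$ is constant on $sT_{n-1}$.*

Granting the claim, let $s\in tT_m$. The number $a_n(s)$ is the average of $a_{n+1}$ over $sK_n$. By Lemma 2.4 ii) and the claim for $n+1$, all values in this average equal $a_{n+1}(s)$. So $a_n=a_{n+1}$ on $tT_m$, hence on $\mathcal U$.

To prove the claim, take $n$ so large that $K_{n-1}$ is adapted to $\varphi$ and Proposition 3.5 applies. Put $K=K_n$ and $u=\exp(p^{n-1}x_i)$. For $z\in\mathbb Z_p$ let $f_z=\varphi\,1_{Ksu^zK}$. The set $Ksu^zK=KsKu^z$ is a disjoint union of $K$-conjugates of $su^zK$. So
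$$\operatorname{tr}(f_z\mid V)=\operatorname{vol}(KsK)\,a_n(su^z).$$
This function of $z$ has period $p$. We will show that it lies in the Tate algebra $L\langle z\rangle$, which forces it to be constant. As the elements $u$ generate $T_{n-1}$ topologically, the claim will follow.

The polynomial $\binom{-z}{j}$ has Gauss norm at most $\omega^{-j}$. By Proposition 3.5, the series $u^{-z}=\sum_j\binom{-z}{j}(u-1)^j$ therefore defines an endomorphism of $M_K\langle z\rangle$. It is semilinear for the automorphism $\exp(-z\operatorname{ad}p^{n-1}x_i)$ of $A\langle z\rangle$. The complex $Q\langle z\rangle$ is a projective resolution of $M_K\langle z\rangle$. So $u^{-z}$ lifts to a semilinear chain endomorphism $\gamma$ of $Q\langle z\rangle$. Let $\gamma_z$ be its specialization at $z\in\mathbb Z_p$.

On the other hand, $u^z$ acts on $F_K$ by $a\otimes y\mapsto u^zau^{-z}\otimes u^zy$. The composite
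$$\varepsilon^z=\beta\circ\gamma_z\circ\alpha\circ u^z$$
is $A$-linear, has finite rank, and induces the identity on $M_K$. It is therefore homotopic to the identity, and we may use it to compute $\operatorname{tr}(f_z\mid V)$.

Write $KsK=\bigsqcup_h hsK$ with $h\in K$, so that $Ksu^zK=\bigsqcup_h hsu^zK$. In (3.1), the factor $u^z$ of $\varepsilon^z$ cancels against $(hsu^z)^{-1}$. Using (2.2), we get in each degree $l$
$$\tau_{f_z}(\varepsilon^z_l)=\sum_{j,h}\varphi\Big(su^z\cdot\mu_j\gamma_z\alpha(s^{-1}h^{-1}m_j)\cdot h\Big).$$
The vectors $\alpha(s^{-1}h^{-1}m_j)$ do not depend on $z$. So $\mu_j\gamma_z\alpha(s^{-1}h^{-1}m_j)h$ lies in $A\langle z\rangle$. Moreover, $u^z=\exp(zp^{n-1}x_i)$ lies in $A(K_{n-1})\langle z\rangle$, and $\varphi(s\,\cdot\,)$ is continuous on $A(K_{n-1})_\lambda$. Hence each summand lies in $L\langle z\rangle$. ∎

**Remark 3.7.** Admissibility of $V$ alone is not enough. Let $G$ be semisimple and non-compact, and let $\Gamma\subset G$ be a cocompact lattice. The module $M=D(G)_\lambda\otimes_{L[\Gamma]}L$ is free over $R$ on $K\backslash G/\Gamma$. Lemma 3.3 gives
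$$\operatorname{tr}(f\mid V)=\int_{G/\Gamma}\sum_{\gamma\in\Gamma}f(x\gamma x^{-1})\,dx .$$
Near a regular semisimple element of $\Gamma$, this form is non-zero and supported on one conjugacy class. So $V$ has no character.

### 3.4. Induced representations

Let $N$ be as in subsection 2.3, with $Z$ acting through $\lambda$, and let $g\in P$. The operator $g^{-1}$ on $N$ lifts to a semilinear endomorphism $\gamma$ of a finite resolution by finitely generated projective $U_\lambda$-modules. With dual bases $(e_{ij},e_{ij}^*)$ in degree $i$, put
$$f_N(g)=\sum_{i,j}(-1)^if\big(g\,e^*_{ij}(\gamma e_{ij})\big).$$
As $f$ is locally invariant, this is a twisted Hattori–Stallings trace. It is independent of the choices and additive in $N$.

**Lemma 3.8.** *For $t\in P\cap G_{\rm rs}$, one has $f_N(t)=\langle f,\operatorname{ch}N((\cdot)^{-1})\rangle(t)$.*

*Proof.* By additivity we may work with $N=\operatorname{Ver}(\chi)$ and its $T$-action. Let $\nu$ be the weight of $\chi$. We must show that $f_N(t)=\chi(t)^{-1}f_\nu(t)$.

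Both $U$ and $U/U\mathfrak n$ are free over $Z$. So the Koszul complex $U_\lambda\otimes\bigwedge^\bullet\mathfrak n$ resolves $U_\lambda/U_\lambda\mathfrak n$. As $\lambda$ is regular, this module is $\bigoplus_{\nu'\in\Xi}\operatorname{Ver}(\nu')$. Choose $h\in S(\mathfrak t_L)$ with $h(\nu)=1$ and vanishing on the rest of $\Xi$. Right multiplication by $h$ is the projector onto $\operatorname{Ver}(\nu)$.

Right multiplication by $x\in\mathfrak t$ lifts to the Koszul complex as $a\otimes v\mapsto ax\otimes v-a\otimes[x,v]$. A basis vector of $\bigwedge^i\mathfrak n$ with $T$-character $\kappa$ therefore contributes $(-1)^i\big(h(\partial)(\kappa^{-1}f)\big)(t)$ to the trace of $h\circ\operatorname{Ad}t^{-1}$. Here $h(\partial)$ is the invariant differential operator on $T$ given by $h$. By (2.1), the sum of all contributions is
$$\big(h(\partial)(\mathsf d_{\mathfrak b}f)\big)(t)=f_\nu(t).$$
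The action of $t^{-1}$ on $\operatorname{Ver}(\chi)$ is $\chi(t)^{-1}\operatorname{Ad}t^{-1}$, which gives the result. ∎

**Theorem 3.9.** *If $Z$ acts on $N$ through $\lambda$, then $V=\mathcal F^G_P(N,\pi)$ has the character*
$$\Theta_V(g)=\sum_{x\in (G/P)^g}\frac{\theta_\pi(g_x)\,\operatorname{ch}N(g_x^{-1})}{|\det(1-\operatorname{Ad}g_x^{-1}\mid\mathfrak g/\mathfrak p)|},\qquad g_x=x^{-1}gx .$$
*Here $\theta_\pi$ is evaluated on the image of $g_x$ in the Levi quotient, and the absolute value is read as a rational number.*

*Proof.* Let $f$ have support $S\subset G_{\rm rs}$. Put $\widetilde G=\{(x,g)\in G/P\times G: g\in P_x\}$. By Lemma 3.8, the function $\Psi(x,g)=f_{N_x}(g)$ on $\widetilde G$ is locally constant with compact support. Take $K$ adapted to $f$, as in Lemma 2.5, and so small that each $\Psi(x,\cdot\,)$ is bi-invariant under $K\cap P_x$.

We apply Lemma 3.3 to $M=\bigoplus M_x$. An element $g^{-1}$ maps $N_x\otimes\pi'_x$ into $M_x$ if $g\in P_xK$, and into another summand otherwise. So on $N_x\otimes\pi_x'$ the diagonal block of $c$ is
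$$m\mapsto\sum_{g\in(S\cap P_x)/(K\cap P_x)}g\otimes g^{-1}m,$$
and each term is $U$-linear.

Let $e_x$ be the projector onto $\pi_x^{K\cap P_x}$. By Lemma 2.5 and flatness of $A$ over $U_\lambda$, a morphism from $A\otimes_RM_x$ in the derived category is determined by its restriction to the $U_\lambda$-module $N_x\otimes(e_x\pi_x)'$. There, the term of $g$ is the tensor product of $n\mapsto g\otimes g^{-1}n$ with the transpose of $e_xge_x$. Hence
$$\operatorname{tr}(f\mid V)=\operatorname{vol}(K)\sum_{x\in K\backslash G/P}\ \sum_{g\in P_x/(K\cap P_x)}\Psi(x,g)\operatorname{tr}(e_xge_x\mid\pi_x).$$
By [HC2], the inner sum is $\int_{P_x}\Psi(x,g)\,\theta_{\pi_x}(g)\,dg$, for the left Haar measure giving $K\cap P_x$ volume one.

The tangent space of $\widetilde G$ at $(x,g)$ is an extension of $\mathfrak g/\mathfrak p_x$ by $\mathfrak p_x$. So the Haar measure of $G$ induces a measure on $\widetilde G$. Since $\operatorname{vol}(K)=\operatorname{vol}(Kx)\operatorname{vol}(K\cap P_x)$ for compatible measures, we get
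$$\operatorname{tr}(f\mid V)=\int_{\widetilde G}\Psi(x,g)\,\theta_{\pi_x}(g).$$
Over $G_{\rm rs}$, the projection $\widetilde G\to G$ is étale with Jacobian $|\det(1-\operatorname{Ad}g^{-1}\mid\mathfrak g/\mathfrak p_x)|$. Changing variables and inserting Lemma 3.8 gives (3.2). ∎

For $N$ trivial this is van Dijk's formula [vD].

### 3.5. Unitary representations

We call $t\in G_{\rm rs}$ *hyperbolic* if $|\alpha(t)|\ge p$ or $|\alpha(t)|\le p^{-1}$ for every root $\alpha$ of its torus.

**Theorem 3.10.** *Let $\Pi$ be an admissible unitary Banach representation such that $\ker\lambda$ kills the dual of $V=\Pi^{\rm la}$. Then $\Theta_V(t)\in\mathcal O$ for all hyperbolic $t$.*

*Proof.* Let $\mathfrak b$ be the Borel subalgebra whose roots satisfy $|\alpha(t)|\ge p$. It is defined over $\mathbb Q_p$. Choose a small lattice $\Lambda=\Lambda^-\oplus(\Lambda\cap\mathfrak t)\oplus\Lambda^+$, with $\Lambda^-\subset\mathfrak n^-$ and $\Lambda^+\subset\mathfrak n$, such that $\operatorname{Ad}(t)\Lambda^-\subset p\Lambda^-$ and $\operatorname{Ad}(t^{-1})\Lambda^+\subset\Lambda^+$. Let $K=K_n$ with $n$ large.

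The index $\iota=(K:K\cap tKt^{-1})$ equals $\prod_{\alpha>0}|\alpha(t)|$. It is a power of $p$ with $|\iota|=|\mathsf d_{\mathfrak b}(t^{-1})|^{-1}$. By (2.1), it suffices to show that $\iota\,c_\nu(t)\in\mathcal O$ for each $\nu\in\Xi$.

The module $\mathcal D=A(K)\otimes_U\operatorname{Ver}(\nu)$ is the completion of $U(\mathfrak n^-)$. Let $t$ act on it by $\operatorname{Ad}t$. This operator is compact of norm at most $1$, and it satisfies the hypothesis of Lemma 3.4. The resulting test function $f$ restricts near $t$ to $t\exp x\mapsto e^{\nu(x)}/\mathsf d_{\mathfrak b}(t\exp x)$. For large $n$, the function $\langle f,\Theta_V\rangle$ is therefore equal to $c_\nu(t)$ on $tK$, hence on $KtK$. Theorem 3.6 and Lemma 3.4 give
$$\iota\,c_\nu(t)=\sum_{a\neq0}a\sum_i(-1)^i\dim\operatorname{Ext}_R^i(M,\mathcal D)_a .$$
It remains to show that $1-\mathsf h/a$ is bijective on $\operatorname{Ext}_R^*(M,\mathcal D)$ when $|a|>1$. We may assume $a\in L$.

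Let $M^\circ$ be the dual of a $G$-stable unit ball in $\Pi$. Let $F^\circ$ be a free resolution of $M^\circ$ over $\mathcal O[[G]]=\mathcal O[G]\otimes_{\mathcal O[K]}\mathcal O[[K]]$. If $\mathcal D^\circ$ is the unit ball of $\mathcal D$, then $\mathsf h$ preserves the $p$-adically complete complex $\operatorname{Hom}_{\mathcal O[[K]]}(F^\circ,\mathcal D^\circ)$. So $1-\mathsf h/a$ is invertible on it.

The $\mathcal O[[K]]$-module $M^\circ$ has a resolution by finitely generated free modules. Hence we may invert $p$, and $1-\mathsf h/a$ is bijective on the cohomology of
$$\operatorname{Hom}_{\mathcal O[[K]]}(F^\circ,\mathcal D)=\operatorname{Hom}_R(\widetilde F,\mathcal D),\qquad\widetilde F=D(G)_\lambda\otimes_{\mathcal O[[G]]}F^\circ .$$

The algebra $D(K)$ is flat over $\mathcal O[[K]]$ by [ST2, Theorem 5.2]. Generators of $\ker\lambda$ form a regular sequence in $D(K)$. This can be checked at each radius, where it follows from Lemma 2.1. Thus $H_j(\widetilde F)=\operatorname{Tor}^Z_j(Z/\ker\lambda,M)$ is a finite sum of copies of $M$, and $H_0(\widetilde F)=M$.

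For a complex $B$ of $D(G)_\lambda$-modules, let $\Phi(B)$ be the cone of $1-\mathsf h/a$ on $\operatorname{RHom}_R(B,\mathcal D)$. We have shown that $\Phi(\widetilde F)=0$. Consider the spectral sequence
$$H^i\Phi(H_j\widetilde F)\Rightarrow H^{i+j}\Phi(\widetilde F).$$
The lowest non-zero cohomology group of $\Phi(M)$ would survive in it. So $\Phi(M)=0$. ∎

Now let $G=\mathrm{GL}_n(E)$ for a finite extension $E/\mathbb Q_p$, with upper triangular Borel subgroup $B$ and diagonal torus $T$. Let $\mathsf X$ be the group of $\mathbb Q_p$-algebraic characters of $T$.

A character $\chi=\chi_1\otimes\dots\otimes\chi_n$ of $T$ is *generic* if no $\chi_i/\chi_j$ with $i\ne j$ is the product of a $\mathbb Q_p$-algebraic character and an integral power of $|\cdot|_E$. A character $\chi'$ is *linked* to $\chi$ if $\chi'\in\chi\mathsf X$ and the two principal series have the same infinitesimal character. Only finitely many characters are linked to $\chi$.

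**Corollary 3.11.** *Let $[E:\mathbb Q_p]$ be even, and let $\Pi$ be as in Theorem 3.10. Suppose that $\Pi^{\rm la}$ has a subquotient $\operatorname{Ind}_B^G\chi$ with $\chi$ generic and not linked to a unitary character. If $\Pi^{\rm la}$ has finite length, then one of its constituents is not an Orlik–Strauch representation.*

For $n=2$ and $p>2$, the length is always finite by [Din, Theorem 1.1].

*Proof.* Suppose the contrary. Then $\Theta=\Theta_{\Pi^{\rm la}}$ is the character of $\operatorname{Ind}_B^G\chi$ plus a finite sum of expressions as in Theorem 3.9. Since these expressions are additive in $\pi$, we may take each $\pi$ irreducible. Put $\mathsf d(t)=\mathsf d_{\mathfrak b}(t^{-1})\in\mathbb Q_p^\times$, and let $\epsilon(y)=y|y|\in\mathbb Z_p^\times$ for $y\in\mathbb Q_p^\times$.

The hyperbolic elements of $T$ fall into $n!$ chambers. Each is a semigroup generating $T$. By Casselman's theorem [Ca], $\theta_\pi$ is given on each chamber by a Jacquet module of $\pi$. So $\epsilon(\mathsf d)\Theta$ is, on each chamber, a finite linear combination of characters of $T$. We examine the coefficients of the characters in $\chi\mathsf X$.

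If $\pi$ is not a subquotient of a smooth principal series, it contributes nothing. Suppose that it is a subquotient of a reducible one, induced from $\sigma$. By [BZ], $\sigma_i/\sigma_j\in|\cdot|_E^{\mathbb Z}$ for two indices in one block of the Levi subgroup. Finite-dimensional locally analytic representations of $\mathrm{SL}_2(E)$ are algebraic. So the corresponding ratio is algebraic for all characters occurring in $N$, and only non-generic characters arise from this term.

If $\pi$ is an irreducible principal series, van Dijk's formula rewrites the term as one with $P=B$. So only terms with $P=B$ matter, and we absorb $\pi$ into $N$.

For $w\in S_n$, the quotient $\mathsf d(t^w)/\mathsf d(t)$ is $(-1)^{[E:\mathbb Q_p]\,l(w)}=1$ times a character of $T$. So a term with $[N]=\sum m_\psi[\operatorname{Ver}(\psi)]$ contributes
$$\sum_\psi m_\psi\sum_{w\in S_n}w*\psi^{-1},\qquad (w*\psi)(t):=\psi(t^w)\,\epsilon\big(\mathsf d(t)/\mathsf d(t^w)\big).$$
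This expression is the same on all chambers, and $w*$ permutes the cosets of $\mathsf X$.

The module $N$ is a direct sum indexed by the cosets of $\mathsf X$. The sum of the $m_\psi$ over one coset is the rank of the corresponding summand over $U(\mathfrak n^-)$, hence non-negative. So each term contributes a non-negative total to $\chi\mathsf X$, and $\operatorname{Ind}_B^G\chi$ contributes at least $1$. Thus some $\chi'\in\chi\mathsf X$ has a non-zero coefficient, the same on every chamber. By (2.1), $\chi'$ is linked to $\chi$.

By Theorem 3.10, $\epsilon(\mathsf d)\Theta$ is bounded on each chamber. By linear independence of characters, $\chi'$ is a linear combination of translates of this function by elements of the chamber. So $\chi'$ is bounded on each chamber. The inverse of a chamber is a chamber, so $\chi'$ is unitary. This is a contradiction. ∎

**Remark 3.12.** For $\mathrm{GL}_2(\mathbb Q_p)$ the sign $(-1)^{l(w)}$ survives. Theorem 3.9 shows that $\operatorname{Ind}(\chi_2\otimes\chi_1\epsilon^{-1})$ and $\operatorname{Ind}(\chi_1\otimes\chi_2\epsilon^{-1})$ have opposite characters. These are the two principal series attached to a generic trianguline Galois representation [LXZ]. So their non-unitary exponents cancel, as Theorem 3.10 demands. In particular, a non-zero representation can have character zero.

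### 3.6. Period domains

We use the setting of [Sp, §3.1]. The group $G$ is split, with Borel pair $(T,B)$ and simple roots $\Delta$. The flag variety $\mathscr F=G/B$ has dimension $n$, and $\mathscr F^{\rm wa}$ is the period domain of the trivial isocrystal. For a dominant weight $\eta$, let $\mathcal E$ be the homogeneous line bundle whose fibre at the base point has weight $\eta+2\rho$. Let $\lambda$ be the central character of $\operatorname{Ver}(\eta)$.

For $I\subsetneq\Delta$, the closed $P_I$-stable subvariety $Y_I\subset\mathscr F\setminus\mathscr F^{\rm wa}$ is the union of the Schubert cells indexed by a set $\Omega_I\subset W$. We put $Y_\Delta=\mathscr F$ and $\Omega_\Delta=W$. For $P=hP_Ih^{-1}$ we put $Y_P=hY_I$ and $c(P)=|\Delta\setminus I|$.

The complex $C_\bullet$ of [Sp, Theorem 3.25] has the twisted Steinberg representation $V_B^G(w)$, for $w\in\Omega_\emptyset$, in degree $n-|\Delta|-l(w)$. Its homology groups are subquotients of finite sums of principal series. A principal series is the space of locally analytic vectors of the corresponding continuous induction. So the homology groups have characters by Theorem 3.6.

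For $g\in G_{\rm rs}$ and a fixed point $x\in\mathscr F(\overline{\mathbb Q}_p)$ of $g$, put
$$a(g,x)=\frac{\operatorname{tr}(g\mid\mathcal E_x)}{\det(1-g\mid T_x^*\mathscr F)},\qquad m(g,x)=\sum_{P\ni g,\ x\in Y_P}\frac{(-1)^{c(P)}}{|\det(1-\operatorname{Ad}g\mid\mathfrak g/\mathfrak p)|}.$$
We call $g$ *elliptic* if it lies in no proper parabolic subgroup.

**Theorem 3.13.** *For all $g\in G_{\rm rs}$,*
$$\sum_i(-1)^i\,\Theta_{H_i(C_\bullet)}(g^{-1})=\sum_{x\in\mathscr F^g}m(g,x)\,a(g,x).$$
*One has $m(g,x)=1$ for $x\in\mathscr F^{\rm wa}$. If $g$ is elliptic, then $\mathscr F^g\subset\mathscr F^{\rm wa}$.*

*Proof.* Let $W^I$ be the set of minimal representatives of $W_I\backslash W$, and let $M_I(w\cdot\eta)$ be the parabolic Verma module. By [Sp, Corollary 2.22],
$$[V_B^G(w)]=\sum_{I:\,w\in W^I}(-1)^{|I|}\big[\mathcal F^G_{P_I}(M_I(w\cdot\eta),1)\big].$$
By [Sp, Lemmas 3.1 and 3.24], $W^I\cap\Omega_\emptyset=W^I\cap\Omega_I$. So the Euler characteristic of $C_\bullet$ is
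$$\sum_{I\subset\Delta}(-1)^{|\Delta\setminus I|}\sum_{w\in W^I\cap\Omega_I}(-1)^{n-l(w)}\big[\mathcal F^G_{P_I}(M_I(w\cdot\eta),1)\big].$$

For regular $t\in T$ and $v\in W$, the weights at the fixed point $vB$ give $a(t,vB)=(-1)^{n-l(v)}\operatorname{ch}\operatorname{Ver}(v\cdot\eta)(t)$. We have $[M_I(w\cdot\eta)]=\sum_{v\in W_I}(-1)^{l(v)}[\operatorname{Ver}(vw\cdot\eta)]$. By [Sp, Proposition 3.7], $Y_I$ is the union of the $P_IwB/B$ with $w\in W^I\cap\Omega_I$. Hence
$$\sum_{w\in W^I\cap\Omega_I}(-1)^{n-l(w)}\operatorname{ch}M_I(w\cdot\eta)(t)=\sum_{x\in Y_I^t}a(t,x).$$
Both sides are invariant under conjugation by $P_I(\overline{\mathbb Q}_p)$. So this identity holds for all regular semisimple elements of $P_I$. The formula now follows from Theorem 3.9.

If $x\in\mathscr F^{\rm wa}$, only $P=G$ contributes to $m(g,x)$. If a fixed point is not weakly admissible, its Harder–Narasimhan filtration [DOR] defines a proper parabolic subgroup over $\mathbb Q_p$. By uniqueness of that filtration, the subgroup contains $g$. ∎

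**Example 3.14.**

a) Let $\Omega\subset\mathbb P^d$ be Drinfeld's half space and $G=\mathrm{GL}_{d+1}(\mathbb Q_p)$. Let $\mathcal E$ be an irreducible homogeneous vector bundle on $\mathbb P^d$ with regular infinitesimal character. By [Or, Theorem 1], $\mathcal E(\Omega)'$ has a finite filtration with two kinds of pieces.

- For each $0\le i\le d$ there is $H^i(\mathbb P^d,\mathcal E)'$, tensored with a smooth generalized Steinberg representation for a parabolic subgroup of corank $i$.
- The other pieces are Orlik–Strauch representations for proper parabolic subgroups.

By Theorem 3.9, $\mathcal E(\Omega)'$ has a character. On elliptic elements the second kind contributes $0$, and the Steinberg factors contribute $(-1)^i$. The eigenlines of an elliptic $g$ lie in no rational hyperplane. So the Atiyah–Bott formula on $\mathbb P^d$ gives
$$\Theta_{\mathcal E(\Omega)'}(g^{-1})=\sum_{x\in\Omega^g}\frac{\operatorname{tr}(g\mid\mathcal E_x)}{\det(1-g\mid T_x^*\Omega)}.$$

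b) Let $G=\mathrm{SL}_2(\mathbb Q_p)$, and let $\mathcal E$ be the $j$-th power of the canonical bundle on $\mathbb P^1$, with $j\ge1$. Let $g$ act on the tangent lines at its two fixed points by $\alpha^{\pm1}$. If $g$ is split, the right side of Theorem 3.13 is
$$\sum_{\pm}\Big(1-\frac1{|1-\alpha^{\pm1}|}\Big)\frac{\alpha^{\mp j}}{1-\alpha^{\mp1}}.$$
If $g$ is elliptic, the bracket is replaced by $1$. This is the shape of Harish-Chandra's formula for the holomorphic discrete series, summed over the two half planes.
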